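\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\n}{\nabla}
\newcommand{\z}{\bar z}
\newcommand{\db}{\bar\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\tr}{\operatorname{tr}}

\title[Areas of minimal two-spheres]{Areas of minimal two-spheres in manifolds
with positive complex sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A basic question of comparison geometry is how a lower bound on curvature limits
the size of minimal submanifolds. Toponogov found the sharp bound for the length
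of a simple closed geodesic on a convex surface, and Marques and Neves found the
sharp bound for the least area of a minimal two-sphere in a three-sphere. In
both cases only the round metric attains the bound. In this paper we prove a
theorem of this kind in every higher dimension. We show that a compact manifold
$M^n$, $n\geq4$, with complex sectional curvature at least $1$ either has
constant curvature $1$ or contains a minimal two-sphere of Morse index $n-2$ and
area strictly less than $4\pi$. The proof uses almost holomorphic sections and
the Ricci flow.
\end{abstract}

\maketitle

\section{Introduction}

Positive curvature tends to make minimal submanifolds small, and one would like
to know the sharp bounds and the metrics which attain them. The model result is
due to Toponogov \cite{To}: on a two-sphere of Gauss curvature at least $1$ a
simple closed geodesic has length at most $2\pi$, and equality forces the metric
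to be round. Marques and Neves \cite{MN1} took up the question of what becomes
of this in higher dimensions, with minimal surfaces in place of geodesics. In
dimension three they gave the following answer.

\begin{theorem}[Marques--Neves]\label{thm:MN}
Let $g$ be a metric on $S^3$ with scalar curvature at least $6$. Unless $g$ has
constant curvature $1$, there is an embedded minimal two-sphere of index at most
one and area less than $4\pi$.
\end{theorem}

We study the same question in dimensions $n\geq4$, where a surface has
codimension at least two. The curvature which then governs the second variation
is the complex sectional curvature. On $T_pM\otimes\C$ we write
$(\cdot,\cdot)$ for the complex bilinear extension of the metric and
$\la v,w\ra=(v,\bar w)$ for the Hermitian one. If $\{v,w\}$ is a unitary basis
of a complex two-plane $\pi$, we put $K(\pi)=\la R(v,w)\bar w,v\ra$. On the unit
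sphere $K\equiv1$.

\begin{definition}
A manifold has \emph{complex sectional curvature at least $\kappa$} if
$K(\pi)\geq\kappa$ for every complex two-plane $\pi$. A \emph{minimal
two-sphere} is a nonconstant harmonic map $u:S^2\to M$. It is a conformal
branched minimal immersion, and its area $A(u)$ equals its energy. Its
\emph{index} is the Morse index of the energy at $u$.
\end{definition}

The complex sectional curvature is at least $\kappa$ if the curvature operator
is, and it is positive if the sectional curvature is strictly quarter-pinched at
each point \cite{MM}. Micallef and Moore \cite{MM} proved that a compact simply
connected manifold of positive complex sectional curvature is a homotopy sphere,
and that it contains a minimal two-sphere of index at most $n-2$. Brendle and
Schoen \cite{BS} showed that it is diffeomorphic to $S^n$. Moore and Ream
\cite{MR} showed that no minimal two-sphere in it has index below $n-2$, and
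counted those of low index for generic pinched metrics.

Theorem \ref{thm:MN} has been extended within dimension three by Song \cite{So},
Talipov \cite{Ta}, and Marques and Neves \cite{MN2}. In higher dimensions there
are upper bounds for minimizing surfaces and systoles, for example those of Zhu
\cite{Z}, Chen and Hong \cite{CH} and Stryker \cite{St}. These require
nontrivial homology and so do not apply to spheres. There are also rigidity
theorems in which an \emph{upper} curvature bound gives a lower bound for the
area \cite{MaR}; on rigidity for Perelman's width see also \cite{Q}. As far as
we know, the sharp upper bound for minimal two-spheres in $S^n$, $n\geq4$, and
its case of equality have been open under every lower curvature bound, even for
the curvature operator. Our main result is:

\begin{theorem}\label{thm:main}
Let $M$ be a compact connected Riemannian manifold of dimension $n\geq4$ with
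complex sectional curvature at least $1$. Then $M$ contains a minimal two-sphere
of index $n-2$ and area at most $4\pi$. Unless $M$ has constant sectional
curvature $1$, it contains one of index $n-2$ and area less than $4\pi$.
\end{theorem}

By the Gauss--Bonnet theorem, every minimal two-sphere in a space of constant
curvature $1$ has area at least $4\pi$, so the result is sharp. Our curvature
hypothesis is stronger than that of Theorem \ref{thm:MN}, and we do not claim
that the sphere is embedded. We do not know whether a bound on the scalar
curvature would be enough.

We now describe the proof. In dimension three one multiplies the unit normal by
the coordinate functions of a conformal map to $S^2$, following Hersch
\cite{He}. In higher codimension the normal bundle is curved, so that there is
no parallel normal field, and a lower bound on the real sectional curvature does
not make up for this.

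\begin{example}
The Fubini--Study metric on $\C P^m$, $m\geq2$, has sectional curvature between
$1$ and $4$. A rational curve of degree $d$ is a minimal two-sphere of index
zero and area $\pi d$. Thus low index does not limit the area when only the real
sectional curvature is at least $1$. Here the minimum of the complex sectional
curvature is zero.
\end{example}

Our substitute for the unit normal comes from Fraser's work \cite{F} on minimal
tori. She twists the complexified normal bundle by a positive bundle, pulled
back under a contracting degree one map to $S^2$. She then finds holomorphic
sections of the product by the Riemann--Roch theorem, and untwists them to get
\emph{almost holomorphic} normal fields. No bound on the normal curvature is
needed. The method was developed further for stable surfaces by Fraser and
Schoen \cite{FS} and by Li and Wang \cite{LW}. We need it with sharp constants,
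and we use it in two forms. For the inequality, we construct almost holomorphic
sections of a Serre dual bundle and transfer them by the Riemann--Roch theorem.
For the case of equality, we twist by a bundle of rank two and find that a
sphere of area $4\pi$ and index $n-2$ is totally geodesic with flat normal
bundle. In that step the twisting bundle is placed inside a trivial bundle, as
in the eigenvalue estimates of Vafa and Witten \cite{VW} and Herzlich \cite{Hz}.

To pass from one extremal sphere to the ambient metric we follow the min-max
width along the Ricci flow, as Marques and Neves did. Their argument rests on an
inequality for the Ricci curvature along a sphere of index one, which again uses
the unit normal. We prove a version of it for nearly extremal spheres, with an
error that is \emph{linear} in the area deficit. By Gronwall's inequality the
deficit then remains zero under the flow, and the strong maximum principle
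finishes the proof.

\section{Proof of the theorem}

Put $r=n-2$. For a metric $g$ on $M$, let $\kappa(g)$ be the minimum of its
complex sectional curvatures. All metrics below have $\kappa(g)>0$. The
universal cover of $M$ is compact by Myers' theorem, and the covering map
preserves the area and the index of a minimal two-sphere. We may therefore
assume that $M$ is simply connected, and so a homotopy sphere \cite{MM}. Three
lemmas on the existence and convergence of minimal two-spheres are proved in the
Appendix.

Let $u$ be a minimal two-sphere and let $0<\kappa\leq\kappa(g)$. In a local
coordinate $z$ write the induced metric as $\lambda^2|dz|^2$ and its area
element as $da=\lambda^2d^2z$, so that $|u_z|^2=\lambda^2/2$. The operator
$\n_{\z}$ makes $u^*TM\otimes\C$ a holomorphic bundle of degree zero. We have
$\n_{\z}u_z=0$ and $(u_z,u_z)=0$. The second variation of energy, extended to a
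Hermitian form, is \cite{MM}
\[
 I(X)=4\int\Bigl(|\n_{\z}X|^2-\la R(X,u_z)u_{\z},X\ra\Bigr)\,d^2z .
\]
The vector $u_z$ spans a holomorphic line subbundle $L$, whose degree is $2$
plus the number of branch points. Let $F=(u^*TM\otimes\C)/L$, which we identify
with the Hermitian complement of $L$. The complexified normal bundle $E$ is the
holomorphic subbundle of $F$ on which $(\cdot,u_z)$ vanishes. It has rank $r$
and degree zero.

Since $H^1(S^2,L)=0$, every $\sigma\in\Gamma(F)$ has a lift
$X_\sigma\in\sigma+\Gamma(L)$, depending linearly on $\sigma$, such that
$\n_{\z}X_\sigma$ is orthogonal to $L$. The curvature bound gives
\begin{equation}\label{eq:lift}
 I(X_\sigma)\leq2\|\db\sigma\|^2-2\kappa\|\sigma\|^2 .
\end{equation}
Here $\db$ is the operator of $F$, and the norms are the $L^2$ norms of the
induced metric; thus $\|\db\sigma\|^2=2\int|\n_{\z}X_\sigma|^2d^2z$. Define
\[
 \lambda_1(u)=\inf\Bigl\{\frac{\int|dh|^2\,da}{\int h^2\,da}:\
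 h\in C^\infty(S^2),\ h\neq0,\ \int h\,da=0\Bigr\}.
\]
This makes sense for branched spheres as well, and it is upper semicontinuous
under smooth convergence of the maps and metrics. The first assertion of the
next lemma is known \cite{MR}.

\begin{lemma}\label{lem:index}
Every minimal two-sphere has index at least $r$. If $u$ is an immersion of index
$r$, then $\lambda_1(u)\geq2\kappa(g)$.
\end{lemma}

\begin{proof}
Take $\kappa=\kappa(g)$. By the Riemann--Roch theorem $E$ has at least $r$
independent holomorphic sections, and (\ref{eq:lift}) gives the first assertion.

Now let $u$ be an immersion. Then $F$ has rank $n-1$ and degree $-2$, so the
Riemann--Roch theorem gives $\dim\ker\db-\dim\ker\db^*=n-3$. The operators
$\db^*\db$ and $\db\db^*$ have the same nonzero eigenvalues, with the same
multiplicities. Hence, by (\ref{eq:lift}),
\begin{equation}\label{eq:count}
 \operatorname{index}(u)\geq n-3+
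 \#\{\text{eigenvalues of }\db\db^*\text{ less than }\kappa\}.
\end{equation}
The vector $u_{\z}$ is orthogonal to $L$. So for a complex function $h$, the
expression $\beta_h=h\,u_{\z}\,d\z$ is a $(0,1)$-form with values in $F$, and
$\|\beta_h\|^2=\int|h|^2da$. Since $\n_{\z}u_z=0$, the $L^2$ product of
$\db\sigma$ with $\beta_h$ is
\[
 2\int\bar h\,\partial_{\z}(\sigma,u_z)\,d^2z
 =-2\int\la\sigma,h_zu_{\z}\ra\,d^2z .
\]
Therefore $\db^*\beta_h=-2\lambda^{-2}h_zu_{\z}$, and
\[
 \|\db^*\beta_h\|^2=2\int|h_z|^2\,d^2z=\frac12\int|dh|^2\,da .
\]
Suppose that $\lambda_1(u)<2\kappa$. Then
$\|\db^*\beta_h\|^2<\kappa\|\beta_h\|^2$ for all nonzero $h$ in the span of the
constants and a first eigenfunction. By (\ref{eq:count}) the index is at least
$n-1=r+1$.
\end{proof}

Call a minimal two-sphere \emph{tight} if it has index $r$ and
$\lambda_1(u)\geq2\kappa(g)$. Let $x=(x_1,x_2,x_3)$ be the inclusion of $S^2$ in
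$\R^3$, and say that $u$ is \emph{balanced} if $\int x\,da=0$. By Hersch's lemma
\cite{He}, every minimal two-sphere can be balanced by a M\"obius transformation
of the domain. Using the $x_i$ as test functions, we get
\begin{equation}\label{eq:hersch}
 \lambda_1(u)A(u)\leq8\pi .
\end{equation}
If equality holds and $u$ is balanced, then each $x_i$ attains the infimum
$\lambda_1(u)$. Its Euler--Lagrange equation shows that $da$ is a constant
multiple of the standard area element.

In particular a tight sphere has area at most $4\pi/\kappa(g)$. Together with
Lemma \ref{lem:compact}, this gives the following compactness property.

\medskip
\noindent$(*)$ \emph{If $g_j\to g$ smoothly and $u_j$ is tight for $g_j$, then
after M\"obius reparametrization a subsequence converges smoothly to a sphere
which is tight for $g$.}
\medskip

To produce tight spheres we use Moore's bumpy metric theorem (\cite{Mo1},
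\cite[Chapter 5]{Mo2}). It states that for a generic metric on a compact
manifold of dimension at least four, all prime closed minimal surfaces,
orientable or not, are free of branch points. Generic metrics are dense in the
smooth topology. Every minimal two-sphere is a branched cover of a prime sphere
or projective plane \cite{GOR}, and in the second case the covering lifts to the
orientable double cover. So for a generic metric every minimal two-sphere can be
written as
\begin{equation}\label{eq:factor}
 u=v\circ\phi,
\end{equation}
where $v$ is an immersed minimal two-sphere and $\phi:S^2\to S^2$ is holomorphic
and nonconstant. Pulling a variation back by $\phi$ multiplies $I$ by
$\deg\phi$, so the index of $v$ is at most that of $u$. By Lemma
\ref{lem:index}, if $u$ has index $r$, then $v$ is tight.

By Lemma \ref{lem:minmax}, every metric has a minimal two-sphere of index $r$
whose area is the min-max width $W(g)$. Hence generic metrics have tight
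spheres, and by $(*)$ so do all metrics. This proves the first assertion of
Theorem \ref{thm:main}.

\medskip

For the second assertion we must look more closely at the normal bundle. Let $u$
be an immersion, and again let $0<\kappa\leq\kappa(g)$. For minimal two-spheres,
the index equals the index of the second variation of area \cite{EM}. On
sections of $E$ this second variation is the Hermitian form (see \cite{F},
\cite{EM})
\begin{equation}\label{eq:Q}
 Q(s)=4\int|\n^\perp_{\z}s|^2\,d^2z-\int\la(2\kappa+P)s,s\ra\,da ,
\end{equation}
where $P$ is the Hermitian endomorphism of $E$ defined by
\[
 \la Ps,s\ra=\frac4{\lambda^2}\Bigl(\la R(s,u_z)u_{\z},s\ra
 +|(\n_zs)^\top|^2\Bigr)-2\kappa|s|^2 .
\]
The curvature bound gives $P\geq0$. It also shows that $u$ is totally geodesic
if $P=0$. In its usual real form, the second variation is
\[
 Q(s)=\int\bigl(|\n^\perp s|^2-\la Us,s\ra\bigr)\,da .
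\]
Here $U$ is real and symmetric, and by the Gauss equation
$\tr U=\tr_u\Ric-2K_u$, where $K_u$ is the Gauss curvature of the induced metric
and $\tr_u$ is the trace over the tangent plane. Comparing the two expressions
by an integration by parts, we find that $2\kappa+P=U+i\Omega$. The real skew
endomorphism $\Omega$ is, up to sign, the curvature of the normal bundle. Since
$P\geq0$, it follows that
\begin{equation}\label{eq:P}
 |U-2\kappa|\leq\tr P,\qquad|\Omega|\leq\tr P .
\end{equation}
Put $\eta=\int\tr P\,da$. By the Gauss--Bonnet theorem,
\begin{equation}\label{eq:ric}
 \int\tr_u\Ric\,da=8\pi+\int\tr U\,da=8\pi+2r\kappa A(u)+\eta .
\end{equation}

The next lemma is the sharp form of Fraser's twisting argument that we need.

\begin{lemma}\label{lem:twist}
Let $u$ be an immersed minimal two-sphere of index at most $r$, and suppose that
$P\geq0$ with $\kappa=1$. Let $f$ be a smooth degree one map from $(S^2,u^*g)$
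to the unit sphere which does not increase lengths. Then $f$ is an isometry,
$P=0$, and the normal bundle of $u$ has a parallel orthonormal frame.
\end{lemma}

\begin{proof}
Regard $f$ as a map into $\R^3$, and split the trivial bundle orthogonally as
\[
 \C^3=V\oplus f^*T^{0,1}S^2,\qquad V=\C f\oplus f^*T^{1,0}S^2 .
\]
The projection of the trivial connection makes $V$ a holomorphic bundle of rank
$2$ and degree $2$. Let $\mathcal H$ be the space of holomorphic sections of
$E\otimes V$. This bundle has rank $2r$ and degree $2r$, so
$\dim\mathcal H\geq4r$ by the Riemann--Roch theorem.

We untwist $s\in\mathcal H$ by regarding it as a section of $E\otimes\C^3$, that
is, as a triple $(s_1,s_2,s_3)$ of sections of $E$. Write $s=a\otimes f+b$, with
$a\in\Gamma(E)$ and $b\in\Gamma(E\otimes f^*T^{1,0}S^2)$. The component of
$\n^\perp_{\z}s$ in $E\otimes V$ vanishes. The derivative of $b$ has no
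component in $E\otimes f^*T^{0,1}S^2$, because the connection of $S^2$ preserves
type. Hence
\[
 \n^\perp_{\z}s=a\otimes(f_{\z})^{0,1},\qquad
 4|\n^\perp_{\z}s|^2\leq\lambda^2|df|^2|a|^2 ,
\]
where the Hilbert--Schmidt norm of $df$ satisfies $|df|^2\leq2$. From
(\ref{eq:Q}) we obtain
\begin{equation}\label{eq:twist}
 \sum_iQ(s_i)\leq-\int\Bigl((2-|df|^2)|a|^2+2|b|^2+\la Ps,s\ra\Bigr)\,da\leq0 .
\end{equation}
The form $\sum_iQ(s_i)$ has index at most $3r$ on $\Gamma(E\otimes\C^3)$. Being
semidefinite on $\mathcal H$, it vanishes on a subspace $\mathcal H_0$ of
dimension at least $r$.

Let $s\in\mathcal H_0$. By (\ref{eq:twist}) we have $b=0$, $Pa=0$ and
$(2-|df|^2)a=0$. The component of $\n^\perp_{\z}s$ along $f$ is then
$\n^\perp_{\z}a$, so $a$ is holomorphic. It follows from (\ref{eq:Q}) that
$Q(a,s')=-2\int\la a,s'\ra\,da$ for all $s'\in\Gamma(E)$. Thus these sections
$a$ form a space $Z$, of dimension at least $r$, of eigensections of the Jacobi
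operator with eigenvalue $-2$. Since the index is at most $r$, the space $Z$ has
dimension $r$ and is the sum of all the negative eigenspaces. The Jacobi
operator is real, so $\bar Z=Z$. Therefore both $a$ and $\bar a$ are holomorphic
for $a\in Z$, which means that $a$ is parallel. So $Z$ contains a real parallel
orthonormal frame of $E$. We conclude that $P=0$ and $|df|^2=2$ everywhere. The
map $f$ is then a local isometry of degree one.
\end{proof}

From now on we assume that the given metric $g_0$ has $\kappa(g_0)\geq1$ and has
no minimal two-sphere of index $r$ and area less than $4\pi$. We must show that
it has constant curvature $1$. Tight spheres exist, so $\kappa(g_0)=1$, and each
of them has area $4\pi$ and gives equality in (\ref{eq:hersch}). Lemma
\ref{lem:twist}, with $f$ the identity, now gives the following.

\medskip
\noindent$(**)$ \emph{Every balanced tight sphere of $g_0$ is a totally geodesic
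isometric immersion of the unit sphere. It has $P=0$ with $\kappa=1$, and its
normal bundle has a parallel orthonormal frame.}
\medskip

We next show that near $g_0$ the width is not attained by multiple covers.

\begin{lemma}\label{lem:width}
Every metric $g$ in some smooth neighborhood of $g_0$ has a tight sphere of area
$W(g)$. In particular, $W(g_0)=4\pi$.
\end{lemma}

\begin{proof}
By $(*)$ and the continuity of $W$, it suffices to treat generic metrics near
$g_0$. If the assertion fails for them, there are generic metrics $g_j\to g_0$
and minimal two-spheres $u_j=v_j\circ\phi_j$ as in (\ref{eq:factor}), of index
$r$ and area $W(g_j)$, with $\deg\phi_j\geq2$. We reparametrize and pass to a
subsequence, so that $u_j\to u$ and $v_j\to v$ smoothly. Here $u$ has index $r$
by Lemma \ref{lem:compact}, and we may take $v$ as in $(**)$. Since $v$ is an
immersion, the derivatives of the $\phi_j$ are uniformly bounded. Hence
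$u=v\circ\phi$ for a holomorphic map $\phi$ of degree at least $2$.

Now $A(u)\geq8\pi$, so $\lambda_1(u)\leq1$ by (\ref{eq:hersch}). Thus the form
$\int(|dh|^2-2h^2)\,da$ is negative definite on a two-dimensional space of
functions. Since $v$ is totally geodesic, its parallel normal frame pulls back
to orthonormal normal fields $e_1,\dots,e_r$ which are parallel in $u^*TM$. The
sectional curvature is at least $1$, so
\[
 I\Bigl(\sum_\alpha h_\alpha e_\alpha\Bigr)
 \leq\sum_\alpha\int\bigl(|dh_\alpha|^2-2h_\alpha^2\bigr)\,da .
\]
The index of $u$ is therefore at least $2r$, a contradiction.
\end{proof}

Let $g(t)$ be the Ricci flow with $g(0)=g_0$, and put
\[
 \kappa(t)=\frac1{1-2(n-1)t},\qquad\text{so that}\quad\kappa'=2(n-1)\kappa^2 .
\]
We claim that $\kappa(g(t))\geq\kappa(t)$ for small $t\geq0$. In an evolving
orthonormal frame the curvature tensor satisfies $\partial_tR=\Delta R+\Phi(R)$,
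where $\Phi$ is Hamilton's quadratic term \cite{Ha}. Write $R=S+\kappa(t)R_0$,
where $R_0$ is the curvature tensor of the unit sphere. By \cite[Lemma 2.1]{BW},
\[
 \partial_tS=\Delta S+\Phi(S)+2\kappa(t)\,\Ric(S)\wedge g ,
\]
where $\wedge$ is the Kulkarni--Nomizu product. The closed convex cone of
curvature tensors with nonnegative complex sectional curvature is invariant
under the equation $S'=\Phi(S)$ (\cite{BS}, \cite{W}). If $S$ lies in this cone,
then $\Ric(S)\geq0$. In that case $\Ric(S)\wedge g$ is a nonnegative curvature
operator, and it lies in the cone too. The claim follows from Hamilton's maximum
principle \cite{Ha}.

For a sphere in $(M,g(t))$ we define $P$ and $\eta$ using $\kappa=\kappa(t)$.
The following estimate is linear in the area deficit, and this is essential for
what follows.

\begin{lemma}\label{lem:linear}
There is $t_1>0$ such that for $0\leq t\leq t_1$ every tight sphere $u$ of
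$g(t)$ is an immersion and satisfies
\[
 \eta\leq4r\bigl(4\pi-\kappa(t)A(u)\bigr).
\]
\end{lemma}

\begin{proof}
Let $t_j\to0$ and let $u_j$ be tight for $g(t_j)$. It is enough to prove the
assertion for all large $j$ in some subsequence. By $(*)$ and $(**)$ we may
assume that $u_j$ converges smoothly to an isometric immersion of the unit
sphere. We may also assume that each $u_j$ is balanced. Indeed, the balancing
transformations stay in a compact set, since otherwise the transformed area
measures would concentrate at a point. For large $j$ the map $u_j$ is an
immersion, and $\sup\tr P\to0$ by $(**)$. We now drop the subscript $j$. Below,
$o(1)$ refers to $j\to\infty$, and $C$ is independent of $j$.

By $(**)$ the normal bundle has an orthonormal frame $e_1,\dots,e_r$ whose
connection form $\omega$ tends smoothly to zero. We change the frame so that in
addition $d^*\omega=0$ for the standard metric of $S^2$, keeping $\omega\to0$ in
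$C^1$. This is possible by the implicit function theorem, because the
linearization of the equation at the trivial connection is the Laplacian on
functions of mean zero. There are no harmonic one-forms on $S^2$, and
$d\omega+\omega\wedge\omega=\pm\Omega\,da$. Hence, in $L^2$ norms,
\[
 \|\omega\|\leq C\|d\omega\|\leq C\|\Omega\|+o(1)\|\omega\| .
\]
By (\ref{eq:P}) it follows that
\begin{equation}\label{eq:omega}
 \|\omega\|^2\leq C\int(\tr P)^2\,da=o(1)\,\eta .
\end{equation}

We have $Q(e_\alpha,e_\beta)\to-8\pi\delta_{\alpha\beta}$, and $Q$ has index
$r$. So $Q$ is nonnegative on the $Q$-orthogonal complement of the span of the
$e_\alpha$. Decomposing an arbitrary section $s$ accordingly, we get
\[
 Q(s)\geq-C\sum_\beta|Q(s,e_\beta)|^2 .
\]
We apply this to $s=x_ie_\alpha$. Since $\int x_i\,da=0$,
\[
 Q(x_ie_\alpha,e_\beta)=\int\Bigl(\la\n^\perp(x_ie_\alpha),\n^\perp e_\beta\ra
 -x_i\la(U-2\kappa)e_\alpha,e_\beta\ra\Bigr)\,da ,
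\]
and by (\ref{eq:P}) this is at most $C(\|\omega\|+\eta)$ in absolute value. By
(\ref{eq:omega}), and since $\eta\to0$, we conclude that
$Q(x_ie_\alpha)\geq-o(1)\eta$. On the other hand $\sum_ix_i^2=1$ and
$\sum_i\int|dx_i|^2da=8\pi$, so
\[
 \sum_{i,\alpha}Q(x_ie_\alpha)=8\pi r+\|\omega\|^2-\int\tr U\,da
 =2r\bigl(4\pi-\kappa A(u)\bigr)+\|\omega\|^2-\eta .
\]
Therefore $(1-o(1))\,\eta\leq2r(4\pi-\kappa A(u))$, and the lemma follows.
\end{proof}

Decrease $t_1$ so that Lemma \ref{lem:width} applies to $g(t)$ for $t\leq t_1$.
Write $W(t)=W(g(t))$ and
\[
 \delta(t)=4\pi-\kappa(t)W(t).
\]
Then $\delta\geq0$, because $W(t)$ is the area of a tight sphere, and
$\delta(0)=0$. The function $W$ is Lipschitz, since
$e^{-C|t-t'|}g(t')\leq g(t)\leq e^{C|t-t'|}g(t')$.

Let $t\in(0,t_1)$ be a point where $W$ is differentiable. Choose $t_j\to t$ with
$t_j\neq t$, and tight spheres $u_j$ of $g(t_j)$ with area $W(t_j)$. By $(*)$ we
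may assume that they converge smoothly to a tight sphere $u$ of $g(t)$, whose
area is $W(t)$. Lemma \ref{lem:derivative} and (\ref{eq:ric}) give
\[
 W'(t)=-\int\tr_u\Ric\,da=-(8\pi+2r\kappa W+\eta).
\]
Hence, by Lemma \ref{lem:linear},
\[
 \delta'=-2(r+1)\kappa^2W+\kappa(8\pi+2r\kappa W+\eta)
 =\kappa(2\delta+\eta)\leq(4r+2)\kappa\,\delta .
\]
This holds almost everywhere, so $\delta\equiv0$ on $[0,t_1]$ by Gronwall's
inequality.

Finally, let $u$ be a tight sphere of $g(t_1)$ with area $W(t_1)$, and write
$\kappa=\kappa(t_1)$. Then $\kappa A(u)=4\pi$, and $\eta=0$ by Lemma
\ref{lem:linear}. So (\ref{eq:ric}) becomes
\[
 \int\tr_u\Ric\,da=2(n-1)\kappa A(u).
\]
The tensor $T=\Ric-(n-1)\kappa(t)g$ is nonnegative for $t\leq t_1$, and we see
that at time $t_1$ it has a unit null vector $w_1$ at some point $p$. Complete
$w_1$ to an orthonormal eigenbasis $w_1,\dots,w_n$ of $\Ric$. In an evolving
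orthonormal frame we have $\partial_tT(w_1,w_1)\leq0\leq\Delta T(w_1,w_1)$ at
$(p,t_1)$. The evolution equation of the Ricci tensor therefore gives
\[
 \sum_{k=2}^n\sec(w_1,w_k)\Ric(w_k,w_k)\leq(n-1)^2\kappa^2 .
\]
Here $\sec(w_1,w_k)\geq\kappa$ and $\Ric(w_k,w_k)\geq(n-1)\kappa$, so all these
inequalities are equalities. Thus the nonnegative function
$\rho=\scal-n(n-1)\kappa(t)$ vanishes at $(p,t_1)$. From
$\partial_t\scal\geq\Delta\scal+\frac2n\scal^2$ we get
$\partial_t\rho\geq\Delta\rho$. By the strong maximum principle, $\rho\equiv0$
for $0\leq t\leq t_1$. The metric $g_0$ therefore has sectional curvature at
least $1$ and scalar curvature $n(n-1)$, and so it has constant curvature $1$.
Theorem \ref{thm:main} is proved.

\medskip

The inequality $P\geq0$ involves only the \emph{half-isotropic} planes, which
are those spanned by vectors $v,w$ with $(v,v)=(v,w)=0$. So Lemma
\ref{lem:twist} also yields the following sharp counterpart, for spheres, of
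Fraser's instability theorem for large tori.

\begin{theorem}
Suppose that $K(\pi)\geq1$ for all half-isotropic planes $\pi$ of $M^n$. If an
immersed minimal two-sphere in $M$ admits a smooth degree one map to the unit
sphere which does not increase lengths and is not an isometry, then its index is
at least $n-1$.
\end{theorem}

\section{Appendix: Min-max two-spheres}

As before, $M$ is a homotopy sphere of dimension $n\geq4$, we write $r=n-2$, and
all metrics have positive complex sectional curvature. The first two lemmas
follow the arguments of Sacks and Uhlenbeck \cite{SU}, Micallef and Moore
\cite{MM}, and Moore and Ream \cite{MR}.

\begin{lemma}\label{lem:compact}
Let $g_j\to g$ smoothly, and let $u_j$ be minimal two-spheres for $g_j$ of index
$r$ and bounded area. After M\"obius reparametrization, a subsequence converges
smoothly to a minimal two-sphere for $g$ of index $r$.
\end{lemma}

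\begin{proof}
By \cite{SU}, a subsequence converges to a harmonic map $u:S^2\to M$, smoothly
away from a finite set $B$ of points where the energy concentrates. At each
point of $B$, suitable dilations of $u_j$ converge smoothly on compact subsets
of $\C$ to a minimal two-sphere. If $B$ is empty, then $u$ is nonconstant,
because the areas of minimal two-spheres have a uniform positive lower bound.
Dilations are M\"obius transformations, so in any case we may reparametrize and
assume that $u$ is nonconstant.

Suppose that after this $B$ contains a point, and let $w$ be a minimal
two-sphere obtained by dilating there. By Lemma \ref{lem:index}, each of $u$ and
$w$ has an $r$-dimensional space of variations on which $I$ is negative
definite. Using logarithmic cut-off functions, we may take these variations to
have compact support in $S^2\setminus B$ and in $\C$ respectively. For large $j$
they give two such spaces for $u_j$, with disjoint supports. Then $u_j$ has
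index at least $2r$, a contradiction. So the convergence is smooth. The index of
$u$ is at most $r$ by lower semicontinuity, and at least $r$ by Lemma
\ref{lem:index}.
\end{proof}

A \emph{sweepout} is a continuous map $\gamma$ from the closed disk $D^r$ to
$C^1(S^2,M)$ which sends $\partial D^r$ to constant maps, and for which the
induced map $S^n\to M$ is not null-homotopic. Sweepouts exist because
$\pi_n(M)\neq0$. The \emph{width} is
\[
 W(g)=\inf_\gamma\max_{y\in D^r}\mathcal E(\gamma(y)),\qquad
 \mathcal E(u)=\frac12\int|du|^2\,dA .
\]
If $g\leq cg'$, then $W(g)\leq cW(g')$. In particular $W$ is continuous.

\begin{lemma}\label{lem:minmax}
There is a minimal two-sphere of index $r$ and area $W(g)$.
\end{lemma}

\begin{proof}
Give the domain the round metric of area one. For $\alpha>1$ define $W_\alpha$
as above, using the Sacks--Uhlenbeck energy
\[
 \mathcal E_\alpha(u)=\frac12\int\bigl((1+|du|^2)^\alpha-1\bigr)\,dA .
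\]
We have $\mathcal E\leq\mathcal E_\alpha$, and $\mathcal E_\alpha\to\mathcal E$
uniformly on any fixed sweepout. Hence $W_\alpha\to W(g)$ as $\alpha\to1$. Also
$W_\alpha>0$, because the maps of small $\alpha$-energy retract onto the
constants \cite{SU}.

By the Morse theory for $\mathcal E_\alpha$ (\cite{MM}, \cite[Chapter 4]{Mo2})
there is a critical point $u_\alpha$ of index at most $r$ with
$\mathcal E_\alpha(u_\alpha)=W_\alpha$. To recall the reason, one perturbs
$\mathcal E_\alpha$ to a Morse function. If all its critical points near the
level $W_\alpha$ had index greater than $r$, an $r$-dimensional sweepout could
be pushed below that level. One then removes the perturbation using the
Palais--Smale condition.

Let $\alpha\to1$ along a sequence. By \cite{SU}, the energies
$\mathcal E(u_\alpha)$ are bounded below by a positive constant, and a
subsequence converges in $C^1$ to a harmonic map $u$ away from a finite set $B$.
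At each point of $B$ a minimal two-sphere bubbles off. If $k$ nonconstant
spheres appear in the limit, then $u_\alpha$ eventually has index at least $kr$
\cite[Theorem 1.4]{MR}. So if $B$ is not empty, it is a single point $p$, and
$u$ is constant. This is ruled out by the balancing condition
\cite[Lemma 2.1]{MR}
\[
 \int x\,\psi_\alpha(|du_\alpha|^2)\,dA=0,\qquad
 \psi_\alpha(t)=\int_0^t\alpha\tau(1+\tau)^{\alpha-2}\,d\tau .
\]
Indeed, $\psi_\alpha(|du_\alpha|^2)\to0$ locally uniformly away from $p$. Since
$\psi_\alpha(t)\geq t/2-1$, its integral over a small disk about $p$ is bounded
below by a positive constant. The component of the balancing integral in the
direction of $p$ would then be positive.

Thus $B$ is empty and $u_\alpha\to u$ in $C^1(S^2,M)$. The limit is nonconstant,
its energy is $\lim W_\alpha=W(g)$, and its index is at most $r$. By Lemma
\ref{lem:index} the index equals $r$.
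\end{proof}

The last lemma differentiates the area along the Ricci flow. It does not assume
that the spheres are nondegenerate or that they belong to a smooth family.

\begin{lemma}\label{lem:derivative}
Let $g(t)$ be a Ricci flow on $M$, and let $t_j\to t>0$. Suppose that minimal
two-spheres $u_j$ for $g(t_j)$ converge smoothly to a minimal two-sphere $u$ for
$g(t)$. Then
\[
 A_{g(t_j)}(u_j)-A_{g(t)}(u)=-(t_j-t)\int\tr_u\Ric\,da+o(|t_j-t|).
\]
\end{lemma}

\begin{proof}
Since $t>0$, the metric $g(t)$ is real analytic \cite{Ba}. Simon's form of the
\L ojasiewicz inequality (\cite{Si1}, \cite[\S3.14]{Si2}) therefore applies to
the harmonic map $u$. It gives constants $C$ and $\theta\in(0,1/2]$ such that
\[
 |\mathcal E_{g(t)}(w)-\mathcal E_{g(t)}(u)|^{1-\theta}
 \leq C\|\tau_{g(t)}(w)\|_{L^2}
\]
for all maps $w$ sufficiently $C^3$ close to $u$, where $\tau$ is the tension
field. Now $\tau_{g(t_j)}(u_j)=0$, and the connections of $g(t_j)$ and $g(t)$
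differ by $O(|t_j-t|)$. Hence $\tau_{g(t)}(u_j)=O(|t_j-t|)$, and
\[
 \mathcal E_{g(t)}(u_j)-\mathcal E_{g(t)}(u)
 =O\bigl(|t_j-t|^{1/(1-\theta)}\bigr)=o(|t_j-t|).
\]
On the other hand, $\partial_tg=-2\Ric$ and $u_j\to u$ give
\[
 \mathcal E_{g(t_j)}(u_j)-\mathcal E_{g(t)}(u_j)
 =-(t_j-t)\int\tr_u\Ric\,da+o(|t_j-t|).
\]
Adding the two equations proves the lemma, since the area of a minimal
two-sphere is its energy.
\end{proof}

\end{document}
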